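\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newfont{\cyr}{wncyr10}
\newcommand{\Sh}{\hbox{\cyr Sh}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\cal C}}
\newcommand{\LL}{{\cal L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\bf Jacobians of Mordell-Weil rank 0 are dense among curves of genus 3}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
Math Subject Classification number (primary): 11G30, (secondary): 11G10, 14G12, 14H40, 14H45

\bigskip
\noindent
{\bf Abstract}

We prove that the smooth plane quartics over $\Q$ whose Jacobians have Mordell-Weil rank 0 are Zariski dense in the moduli space of curves of genus 3. The same holds for rank 1. Our curves of rank 0 have absolutely simple Jacobians and points over every completion of $\Q$, but no point over any field of odd degree. The proof is a 2-descent using bitangents, carried out along a pencil of curves. A Selmer group alone does not give rank 0 here, so we also descend on divisors of odd degree and show that the 2-part of the Tate-Shafarevich group has order 4.

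\section{Introduction}

In \cite{Sc}, Schaefer computes Selmer groups of Jacobians by evaluating functions on divisors. The most complete Diophantine information comes when the rank turns out to be 0, since one then controls the points of low degree over all number fields at once. His examples of rank 0 are cyclic covers of the line. He also treats one plane quartic, using its bitangents, and finds rank 2.

One expects rank 0 to be common, whether or not the curve has automorphisms. The usual way to produce it is to twist, and a general curve of genus at least 3 has no twists. Counting Selmer elements gives small ranks for quartics with a marked point \cite{Th1}. On a general quartic, however, a rational point already forces the rank to be positive. As far as we know, it has been an open possibility that all genus 3 curves over $\Q$ of rank 0 lie on a proper subvariety of the moduli space ${\cal M}_3$.

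We show that they do not. Theorem~\ref{main} gives a Zariski dense set of smooth plane quartics $C$ over $\Q$ for which the Jacobian $J$ has no endomorphisms other than $\Z$, the group $J(\Q)$ is finite, and $\Sh(\Q,J)[2^\infty]\cong(\Z/2\Z)^2$. These curves violate the Hasse principle and have only finitely many points of degree at most 3. Theorem~\ref{one} gives a dense set with rank exactly 1.

No conjecture is assumed. The analytic input for rank 0 is a theorem from a recent preprint of Achenjang and Woo, quoted as Theorem~\ref{aw}. The result falls short of what should be true: we do not obtain a positive proportion of curves, and we say nothing about general curves of genus 4 or more.

In Section~\ref{desc} we develop the descent for a pencil of curves of any genus, under two assumptions. In Section~\ref{quart} we construct pencils of quartics that satisfy them and sweep out ${\cal M}_3$. Section~\ref{lit} discusses earlier work and the origin of the ideas used.

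\section{The descent}
\label{desc}

Let $\CC\rightarrow\PP^1$ be a flat projective family of curves over $\Q$ whose generic fiber is smooth and geometrically connected, of genus $g\geq2$. For a point $(x:y)$ of $\PP^1$ we put $\omega=x+iy$, and write $C_\omega$ for the fiber and $J_\omega$ for its Jacobian. Let $M$ be the 2-torsion of the Jacobian of the generic fiber. Let $\la\ ,\ \ra$ be the Weil pairing on $M$, with values in $\F_2$.

\head{Assumption I:}
\begin{enumerate}
\item[(a)] Over $\Q(x/y)$, the generic fiber has divisors representing all elements of $M$, and divisors of degrees $2$ and $g-1$.
\item[(b)] The singular fibers lie over the zeros of $\Lambda_\infty=x^2+y^2$ and of finitely many non-proportional forms $\Lambda_j={\rm Im}(\omega\overline{\omega}_j)$, where $j\in\LL$ and $\omega_j\in\Z[i]$. Each is geometrically integral with one singular point. This point is a node of the fiber and an ordinary double point of $\CC$.
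\item[(c)] Let $v_j\in M$ be the vanishing cycle at $\Lambda_j=0$. The $v_j$ with $j\in\LL$ span $M$.
\item[(d)] There is an $\omega_0\in\Z[i]$ such that $C_{\omega_0}$ is smooth and has a rational point.
\end{enumerate}

The $v_j$ are non-zero since the fibers are irreducible. The two fibers over $\Lambda_\infty=0$ have the same vanishing cycle since Galois acts trivially on $M$.

For a field $K$ of characteristic 0 let $M_K=M\otimes K^*/K^{*2}=H^1(K,M)$, written additively. For $\gamma\in M_K$ and $m\in M$ we have $\la\gamma,m\ra\in K^*/K^{*2}$. A discrete valuation of $K$ gives $\ord\gamma\in M$. On $M_{\Q_v}$, the cup product of $m\otimes a$ and $m'\otimes b$ is $\la m,m'\ra$ times the Hilbert symbol $(a,b)_v$, viewed in $\F_2$.

\subsection{The map $F$ and its local images}

Choose a basis $\eta_1,\ldots,\eta_{2g}$ of $M$ and functions $f_k$ on the generic fiber with $(f_k)=2D_k$ and $[D_k]=\eta_k$. The fibers are integral, so we can multiply $f_k$ by a homogeneous function of $x$ and $y$ to remove the vertical part of its divisor. The square roots of the $f_k$ then define an \'etale $M$-torsor $\varphi$ on the smooth locus of the family, pulled back to ${\bf A}^2-\{0\}$. We have $\la\varphi,\eta_k\ra=f_k$. Define $d_0\in M$ by letting $\la d_0,\eta_k\ra$ be the parity of the degree of $f_k$ in $(x,y)$.

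Suppose $C_\omega$ is smooth and defined over $K$. Evaluating $\varphi$ gives a homomorphism $F$ from classes of $K$-rational divisors on $C_\omega$ to $M_K$. In degree 0 it is the coboundary map of the 2-descent \cite[Thm.\ 2.3]{Sc}. We will use it in all degrees.

Near each node, $\CC$ is given geometrically by $uu'=s^2$, where $s$ is a local parameter on $\PP^1$. By the Picard-Lefschetz formula, the class $\tau_m=F(m)$ of $m\in M$ on the generic fiber is therefore
\begin{equation}
\label{tau}
\tau_m=c_m+\sum_{j\in\LL\cup\{\infty\}}\la m,v_j\ra\,v_j\otimes\Lambda_j,\qquad c_m\in M_\Q.
\end{equation}
Since $\tau_m$ is homogeneous of degree 0, we have
\begin{equation}
\label{sum}
\sum_{j\in\LL}\la m,v_j\ra v_j=0.
\end{equation}
For each $j$ fix $m_j\in M$ with $\la m_j,v_j\ra=1$ and put $\tau_j=\tau_{m_j}$.

For $j\in\LL$ let $k_j=\Q$ and $\lambda_j=\Lambda_j$, and parametrize the line $\lambda_j=0$ by $\omega=s\omega_j$. Let $k_\infty=\Q(i)$ and $\lambda_\infty=x+iy$, and use the coordinate $s=x-iy$ on the line $\lambda_\infty=0$. The double cover defined by $v_j$ splits on the complement of the vanishing cycle. It is thus geometrically trivial on the smooth part of the fiber over $\lambda_j=0$, and there
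\begin{equation}
\label{const}
\la\varphi,v_j\ra=a_j\,s^{\la d_0,v_j\ra},\qquad a_j\in k_j^*/k_j^{*2}.
\end{equation}

Let $V$ be the group of triples $\xi=(n,c,\epsilon)$ with $n\in\F_2$, $c\in M_\Q$ and $\epsilon\in\F_2^{\LL\cup\{\infty\}}$. We call $\xi$ even or odd according to $n$. Put
\[
\gamma_\xi=c+\sum_j\epsilon_jv_j\otimes\Lambda_j,\qquad d(\xi)=nd_0+\sum_{j\in\LL}\epsilon_jv_j.
\]
Since $\la v_j,v_j\ra=0$, we can restrict $\la n\varphi+\gamma_\xi+\epsilon_j\tau_j,v_j\ra$ to $\lambda_j=0$. The result has the form
\[
r_j(\xi)\,s^{\la d(\xi),v_j\ra},
\]
and this defines a homomorphism $r_j:V\rightarrow k_j^*/k_j^{*2}$.

\head{Definition:} Let $G$ be the group of $\xi\in V$ with $d(\xi)=0$ and $r_j(\xi)=1$ for all $j\in\LL$.

\head{Assumption II:} The group $G$ has no odd element, and $\dim G\leq2g+1$.

\medskip
If $C_\omega(\Q_v)\neq\emptyset$, let $W_v\subset\F_2\oplus M_{\Q_v}$ be the group of pairs $(\deg D,F(D))$ for divisors $D$ over $\Q_v$. Its even part $W_v^0$ is the image of $J_\omega(\Q_v)$, which is its own annihilator under the cup product. The group $W_v$ is locally constant in $\omega$, since its order is fixed and divisors generating it can be deformed.

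The theta group of twice the principal polarization gives quadratic forms $Q_v$ on the $M_{\Q_v}$. The bilinear form attached to $Q_v$ is the cup product, $Q_v$ vanishes on $W_v^0$, and $\sum_vQ_v(\gamma)=0$ for $\gamma\in M_\Q$ (see \cite[\S4]{PR}). The open subset of $\PP^1$ over which the fibers are smooth has trivial Picard group. So $m_j$ lifts to a section of the theta group over it. The square $\theta_j$ of that section is a constant times a monomial in the $\Lambda$'s. The Brauer class obstructing a lift of $m_j\otimes a$ to the theta group is the quaternion algebra $(a,\theta_j(\omega))$. Thus
\begin{equation}
\label{theta}
Q_v(m_j\otimes a)=(a,\theta_j(\omega))_v.
\end{equation}

Choose an open sector $U_\infty\subset{\bf C}$ around $\omega_0$ containing no zero of any $\Lambda_j$. Choose an integer $N$ such that $N$ times its angle is more than a full turn. Let $S_0$ be a finite set of places of $\Q$ containing $\infty$ and all primes up to $N\cdot\#\LL+2$. We take $S_0$ so large that the following hold.
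\begin{itemize}
\item The family, the description of its singular fibers, $\varphi$ and (\ref{const}) extend over $\Z[1/S_0]$.
\item For $p\notin S_0$, every fiber over $\F_p$ has a smooth $\F_p$-point.
\item The $c_m$, the $a_j$, the constants in the $\theta_j$ and the non-zero numbers $\Lambda_k(\omega_j)$ are made from $S_0$-units.
\end{itemize}
For $S\supset S_0$ let $V_S$ consist of the $\xi$ for which $c$ is made from $S$-units. Then $r_j(V_S)$ consists of classes of $S$-units.

\begin{lemma}
\label{local}
Let $p\notin S_0$. Let $\omega\in\Z_p\oplus\Z_pi$ be indivisible by $p$, with $C_\omega$ smooth. Then $C_\omega(\Q_p)\neq\emptyset$. If $p$ divides no $\Lambda_j(\omega)$, then $W_p$ consists of the pairs $(n,\gamma)$ with $\ord\gamma=0$.

Suppose that $\ord_p\Lambda_j(\omega)$ is odd. For a pair with $\ord\gamma=ev_j$, where $e=e_p(\gamma)\in\F_2$, let $\chi_p(n,\gamma)=\pm1$ be the quadratic character of
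\[
\la\gamma+e\tau_j(\omega),v_j\ra\cdot\bigl(a_js^{\la d_0,v_j\ra}\bigr)^n
\]
at the prime of $k_j$ over $p$ dividing $\lambda_j(\omega)$. Then the following hold.
\begin{enumerate}
\item[(i)] The group $W_p$ consists of those pairs for which $\chi_p$ is defined and equals $1$.
\item[(ii)] If $\chi_p(0,\gamma)=-1$ and $\gamma'\in W_p^0$, then $\gamma\cup\gamma'=e_p(\gamma')$.
\item[(iii)] If $\chi_p(0,\gamma)=-1$, then $Q_p(\gamma)=e_p(\gamma)+\kappa_j$, where $\kappa_j\in\F_2$ depends only on $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift a smooth point of the reduction to $R\in C_\omega(\Q_p)$. Then $\ord F(R)=0$, and $W_p$ is generated by $W_p^0$ and $(1,F(R))$. In the case of good reduction, $W_p^0$ is the unramified subgroup.

In the nodal case, the component group of the N\'eron model is cyclic, and points of the identity component have unramified image. So $\ord W_p^0$ is cyclic. It contains $\ord\tau_j(\omega)=v_j$. The unramified part of $W_p^0$ therefore has dimension $2g-1$. It is orthogonal to $\tau_j(\omega)$, so it consists of all unramified $\gamma$ with $\la\gamma,v_j\ra$ a square. Together with (\ref{const}), applied to $R$, this proves (i).

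If $\chi_p(0,\gamma)=-1$, then $\gamma=\gamma_0+m_j\otimes\nu$ with $\gamma_0\in W_p^0$ and $\nu$ a non-square unit. We have $(m_j\otimes\nu)\cup\gamma'=\la m_j,\ord\gamma'\ra$, which gives (ii). It follows that $Q_p(\gamma)=e_p(\gamma)+Q_p(m_j\otimes\nu)$. By (\ref{theta}), the last term is the parity of the exponent of $\Lambda_j$ in $\theta_j$.
\end{proof}

Let $C=C_\omega$ be defined over $\Q$ and have points everywhere locally, and let $J=J_\omega$. The extended Selmer group of $C$ is the group of pairs in $\F_2\oplus M_\Q$ that lie in every $W_v$. Its even part is the Selmer group $S^2(\Q,J)$.

\begin{lemma}
\label{ct}
If $\dim S^2(\Q,J)\leq2g+1$, then the extended Selmer group has an odd element. If $\dim S^2(\Q,J)\leq2g+2$ and there is no odd element, then $J(\Q)$ is finite, $\Sh(\Q,J)[2^\infty]\cong(\Z/2\Z)^2$, and $C$ has no rational divisor of odd degree.
\end{lemma}

\begin{proof}
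Write $\Sh=\Sh(\Q,J)$. The divisor of degree 2 shows that the class $X$ of $\Pic^1(C)$ lies in $\Sh[2]$. The divisor of degree $g-1$ shows that the Cassels-Tate pairing is alternating (see \cite{PS}).

Choose points $R_v\in C(\Q_v)$. By Poitou-Tate duality, an odd element exists if and only if $\sum_vF(R_v)\cup\gamma=0$ for every $\gamma\in S^2(\Q,J)$. This sum is the Brauer-Manin pairing of $(R_v)$ with $\varphi\cup\gamma$. By a theorem of Manin (see \cite[\S6.2]{Sk}), it equals the Cassels-Tate pairing of $X$ with the image of $\gamma$. So an odd element exists exactly when $X$ is orthogonal to $\Sh[2]$.

We have $\dim S^2(\Q,J)=2g+{\rm rank}\,J(\Q)+\dim\Sh[2]$. In the first case $\dim\Sh[2]\leq1$, so the pairing vanishes on $\Sh[2]$. In the second case it does not vanish. Hence the rank is 0 and the pairing is non-degenerate on $\Sh[2]\cong(\Z/2\Z)^2$. No non-zero element of $\Sh[2]$ is then a double in $\Sh$. Finally, a rational divisor of odd degree would give an odd element.
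\end{proof}

\subsection{Prime values}

We use the following case of \cite[Thm.\ A]{AW}.

\begin{thm}[Achenjang-Woo]
\label{aw}
Let $L_1,\ldots,L_k\in\Z[u,u']$ be linear polynomials whose homogeneous parts are pairwise linearly independent. Let $H=(au+b)^2+(a'u'+b')^2$, with $a,b,a',b'\in\Z$ and $aa'\neq0$. If no prime divides all values of $HL_1\cdots L_k$, then $H,|L_1|,\ldots,|L_k|$ are simultaneously prime for infinitely many $(u,u')\in\Z^2$.
\end{thm}

This statement gives no control at the real place. We recover it by using one extra prime to rotate the solutions. Fix a split prime $\ell=\pi\overline\pi\notin S_0$. Let $U_\ell$ be the set of $\omega\in\Z_\ell\oplus\Z_\ell i$ with $\omega\equiv1\pmod{\overline\pi}$ and $\omega/\pi^h\equiv1\pmod\pi$ for some odd $h>0$.

\head{Definition:} A system is a finite set of places $S\supset S_0\cup\{\ell\}$, together with non-empty open sets $U_v$ for $v\in S$. The sets $U_\infty$ and $U_\ell$ are those above, and $U_p\subset\Z_p\oplus\Z_pi$. On $U_v$ we require that $C_\omega$ be smooth with a $\Q_v$-point, and that $W_v$ and the square classes of the $\lambda_j(\omega)$ in $k_j\otimes\Q_v$ be constant. An element $\omega\in\Z[i]$ is admissible if it lies in every $U_v$ and each $\Lambda_j(\omega)$ is an $S$-unit times a prime $p_j\notin S$.

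\medskip
Lemma~\ref{local} shows that $U_\ell$ meets the requirements. For an admissible $\omega$, the primes $p_j$ are distinct.

\begin{lemma}
\label{primes}
Every system has an admissible element.
\end{lemma}

\begin{proof}
Choose $\omega'\in\Z[i]$ lying in $U_p$ for all finite $p\in S$. Let $\beta\in\Z[i]$ be the $S$-part of $\omega'$, and $b_j$ the $S$-part of $\Lambda_j(\omega')$. Let $B$ be a high power of the product of the primes in $S$. Then
\[
\omega=\omega'+\beta B(u+iu'),\qquad u,u'\in\Z,
\]
lies in those same sets $U_p$, and $\Lambda_j(\omega)$ has $S$-part $b_j$ for $j\in\LL$. Both statements also hold for $\rho\omega$ when $\rho=\pi^h$ and $h>0$ is sufficiently divisible.

The arguments of these $\rho$ are dense in the circle, since $\pi/\overline\pi$ is not a root of unity. So we can choose $\rho_1,\ldots,\rho_N$ among them such that the sectors $\rho_k^{-1}U_\infty$ cover ${\bf C}^*$ and the forms $\Lambda_j(\rho_k\omega)$, with $j\in\LL$, are pairwise non-proportional.

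Apply Theorem~\ref{aw} to the polynomials $\Lambda_j(\rho_k\omega)/b_j$ and $\Lambda_\infty(\omega/\beta)$ in $u,u'$. Their values are prime to $S$. Modulo a prime $p\notin S$, their product vanishes only when $\omega$ lies on one of at most $N\cdot\#\LL+2$ lines through the origin, and there are $p+1$ such lines in all. So a solution $\omega$ exists. One of the $\rho_k\omega$ lies in $U_\infty$, and it is admissible.
\end{proof}

\subsection{Computing the Selmer group}
\label{steps}

Let $A$ be a thin subset of $\PP^1(\Q)$. We build a system, one prime at a time, whose admissible elements avoid $A$ and satisfy the second part of Lemma~\ref{ct}.

\head{Step 1.} Choose the first local conditions.

For finite $p\in S_0$ let $U_p$ be a small neighborhood of $\omega_0$. Include $\infty$ and $\ell$. By \cite[Thm.\ 3.5.3]{Se}, there are finitely many further primes with open conditions that together exclude $A$. Add these and shrink their open sets. By Lemma~\ref{local} we obtain a system.

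From now on, to add a prime $q\notin S$ of type $(j,\nu)$, where $j\in\LL$ and $\nu\in\F_q^*$, means to use the set
\[
U_q=\{\omega:\ \omega\equiv\nu\omega_j\ ({\rm mod}\ q),\quad\Lambda_j(\omega)\equiv q\ ({\rm mod}\ q^2)\}.
\]

\head{Step 2.} Make the extended Selmer group independent of the admissible element.

Choose $\LL_0\subset\LL$ such that the $v_j$ with $j\in\LL_0$ are a basis of $M$. For each $j\in\LL_0$ add a prime $q_j$ of type $(j,1)$ and a prime $q_j'$ of type $(j,\nu)$, with $\nu$ a non-residue. Take each of these primes congruent to 1 modulo 8 and modulo all primes already in $S$. Put $g_j=q_jq_j'$, and let $\Gamma\subset\Q^*/\Q^{*2}$ be the group generated by the $g_j$.

Every prime added later will split in each $\Q(\sqrt{g_j})$. By quadratic reciprocity we will always have
\begin{equation}
\label{jacobi}
\Bigl(\frac{a}{g_j}\Bigr)=1\quad\hbox{for every $S$-unit $a$ prime to $g_j$.}
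\end{equation}

Let $\omega$ be admissible. By Lemma~\ref{local}, each element of the extended Selmer group is $(n,\gamma_\xi(\omega))$ for a unique $\xi\in V_S$. Multiply its conditions at $q_j$ and $q_j'$. There $s$ is $1$ and $\nu$ respectively. The factor $r_j(\xi)$ contributes nothing, by (\ref{jacobi}). Neither does the value of $\la\tau_j,v_j\ra$ at $\omega_j$, which is an $S_0$-unit and so a square modulo both primes. What remains is $\la d(\xi),v_j\ra=0$. Thus $d(\xi)=0$.

For $\xi\in V_S$ with $d(\xi)=0$, Hilbert reciprocity in $k_j$ gives
\begin{equation}
\label{recip}
\chi_{p_j}(n,\gamma_\xi(\omega))=\prod_w\bigl(r_j(\xi),\lambda_j(\omega)\bigr)_w,
\end{equation}
where $w$ runs over the places of $k_j$ above $S$ and the symbols have values $\pm1$. The right side depends only on the system. So do the conditions at the places of $S$. The extended Selmer group is therefore a subgroup $\Sigma(S)$ of $V_S$ that does not depend on $\omega$. We write $\Sigma^0(S)$ for its even part.

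\head{Step 3.} Reduce the Selmer group to a subgroup of $G$.

\begin{lemma}
\label{detect}
If $\xi\in\Sigma(S)$ is not in $G$, then $r_k(\xi)\notin\Gamma$ for some $k\in\LL$.
\end{lemma}

\begin{proof}
Suppose that all $r_k(\xi)$ with $k\in\LL$ lie in $\Gamma$. Write $c=c_0+c'$, where $c_0$ is made from $S_0$-units and $c'$ from the positive primes in $S-S_0$. Then
\[
r_k(\xi)=r_k(n,c_0,\epsilon)\,\la c',v_k\ra.
\]
The first factor is an $S_0$-unit, so it is trivial. Thus $(n,c_0,\epsilon)\in G$. Since the $v_k$ span $M$, we also have $c'=\sum_{j\in\LL_0}\mu_j\otimes g_j$ with $\mu_j\in M$. The condition at $q_j$ forces $\mu_j\in\{0,v_j\}$.

For $k\in\LL$ different from $j$, equation (\ref{jacobi}) gives
\[
\Bigl(\frac{g_j}{p_k}\Bigr)=\Bigl(\frac{p_k}{g_j}\Bigr)=\Bigl(\frac{\Lambda_k(\omega)}{g_j}\Bigr)
=\Bigl(\frac{\Lambda_k(\omega_j)}{q_j}\Bigr)\Bigl(\frac{\nu\Lambda_k(\omega_j)}{q_j'}\Bigr)=-1.
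\]
Since $\la\mu_j,v_j\ra=0$, the condition at $p_k$ now reads $\la\sum\mu_j,v_k\ra=0$. This holds for all $k\in\LL$. So $\sum\mu_j=0$, every $\mu_j$ is 0, and $\xi\in G$.
\end{proof}

Given such $\xi$ and $k$, choose a prime $q\notin S$ modulo which every $g_j$ is a square and $r_k(\xi)$ is not. Add $q$ with type $(k,1)$ to get a system $S'$. Let $\omega$ be admissible for $S'$, and put $p=p_k$. We compare (\ref{recip}) for $S$ and for $S'$. On $V_S$ nothing changes when $j\neq k$. When $j=k$, the right side gains the Legendre symbol of $r_k$ at $q$. This gives three facts.
\begin{enumerate}
\item[(A)] The group $\Sigma(S')\cap V_S$ consists of the $\xi'\in\Sigma(S)$ with $r_k(\xi')$ a square modulo $q$.
\item[(B)] It has index at most 2 in $\Sigma(S')$, and an element outside it has $e_q\neq e_p$.
\item[(C)] The pair $(n,\gamma_\xi(\omega))$ lies in $W_v$ for $v\neq p,q$, and has $\chi_p=\chi_q=-1$.
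\end{enumerate}

Suppose $\xi$ is even, and let $\xi'\in\Sigma^0(S')$. The local cup products of $\gamma_\xi(\omega)$ and $\gamma_{\xi'}(\omega)$ sum to 0. By (C) and Lemma~\ref{local}(ii), this says that $\xi'$ has $e_q=e_p$. By (A) and (B), the group $\Sigma^0(S')$ is then a proper subgroup of $\Sigma^0(S)$. After finitely many repetitions we have $\Sigma^0(S)\subset G$.

\head{Step 4.} Remove the odd elements.

We now use Assumption II. We have $\dim\Sigma^0(S)\leq2g+1$, so Lemma~\ref{ct} provides an odd $\xi\in\Sigma(S)$. It is not in $G$. Use it to add one more prime $q$, exactly as in Step 3. From (A) and (B) we get $\dim\Sigma^0(S')\leq2g+2$.

Suppose that $\xi'\in\Sigma(S')$ is odd. If $\xi'\in V_S$, then $\xi'-\xi\in\Sigma^0(S)\subset G$. Hence $r_k(\xi')=r_k(\xi)$, which contradicts (A). So $\xi'$ has $e_q\neq e_p$.

Now consider $\gamma=\gamma_{\xi'-\xi}(\omega)$. It lies in $W_v^0$ for $v\neq p,q$. It has $\chi_p(0,\gamma)=\chi_q(0,\gamma)=-1$ and $e_p(\gamma)\neq e_q(\gamma)$. Lemma~\ref{local}(iii) gives
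\[
0=\sum_vQ_v(\gamma)=(e_p(\gamma)+\kappa_k)+(e_q(\gamma)+\kappa_k)=1.
\]
Thus $\Sigma(S')$ has no odd element. By Lemmas~\ref{ct} and \ref{primes}, we have proved the following.

\begin{thm}
\label{pencil}
Under Assumptions I and II, the set of points of $\PP^1(\Q)$ whose fiber $C$ has the following properties is not thin. The curve $C$ is smooth, has points everywhere locally, and has no rational divisor of odd degree. Its Jacobian $J$ has Mordell-Weil rank 0, and $\Sh(\Q,J)[2^\infty]\cong(\Z/2\Z)^2$.
\end{thm}

\section{Pencils of smooth plane quartic curves}
\label{quart}

We recall some classical facts (see \cite[chaps.\ VII, IX]{DO}). The blow-up of seven points $P_1,\ldots,P_7$ in general position in the plane is a double cover of $\PP^2$, branched along a smooth quartic $C$. Over $\overline\Q$, every smooth quartic arises in this way. The 56 exceptional curves lie in pairs over the 28 bitangents, and the two curves of a pair meet over the points of contact. If the $P_a$ are rational, then so are the bitangents. Their contact divisors have degree 2 and their differences generate $M=J[2]$. This gives Assumption I(a).

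Let $h,e_1,\ldots,e_7$ be the usual basis of the Picard group of the surface. The classes orthogonal to the canonical class form a root lattice of type $E_7$. This lattice maps onto $M$, compatibly with the pairings, and a difference of exceptional curves goes to the difference of their contact divisors. We can identify $M$ with the subsets of $\{1,\ldots,7\}$ modulo complements, with
\[
\la A,B\ra=\#A\cdot\#B+\#(A\cap B).
\]
A class in the lattice goes to the set of $a$ for which its product with $e_a$ is odd. We write sets without commas.

\begin{lemma}
\label{node}
Fix six of the points, in general position, and let $Y$ be the cubic surface obtained by blowing them up. Let the remaining point move on a smooth curve in $Y$. Suppose that, at some point, this curve meets exactly one line $L$ of $Y$, and does so transversally. Then the quartic at that point is integral with a single node, which is an ordinary double point of the total space. Its vanishing cycle is the image in $M$ of the class of the strict transform of $L$.
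\end{lemma}

\begin{proof}
Let $B$ be the curve, and blow up $Y\times B$ along the graph of the inclusion. In the special fiber, the strict transform $\tilde L$ is the only $(-2)$-curve. The anticanonical map contracts it, so the quartic has one node. It is therefore integral.

The normal bundle of $L$ in $Y\times B$ is ${\cal O}(-1)\oplus{\cal O}$. By transversality, the graph does not point in the direction of the summand ${\cal O}$. So the normal bundle of $\tilde L$ is ${\cal O}(-1)^2$, and $\tilde L$ contracts to an ordinary double point of the threefold. The branch surface then has an ordinary double point too.

Let $\alpha$ be the class of $\tilde L$. An exceptional curve orthogonal to $\alpha$ gives a bitangent that misses the node. The difference of two such contact divisors is orthogonal to the vanishing cycle. We claim that these differences span the hyperplane $\alpha^\perp$ of $M$. The Weyl group is transitive on roots, so we may take $\alpha=e_1-e_2$. The curves $e_3,\ldots,e_7$ and $h-e_3-e_4$ give the five independent differences $\{34\}$, $\{35\}$, $\{36\}$, $\{37\}$ and $\{345\}$. This proves the claim and identifies the vanishing cycle.
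\end{proof}

\subsection{The pencils}

Put
\[
P_a=(z_a^2:z_a:1)\quad(1\leq a\leq5),\qquad P_6=(-1:0:1),\qquad P_7=(-t:0:1).
\]
The first five points lie on the conic $XZ=Y^2$ and the last two lie on its secant $Y=0$. Over $\overline\Q$, seven general points can be brought to this form. So the family with parameters $z_1,\ldots,z_5,t$ dominates ${\cal M}_3$.

The conic and the secant are the two exceptional curves over one bitangent. Their common points $R=(0:0:1)$ and $R'=(1:0:0)$ thus give points of $C$. To obtain rank 0 we must make these conjugate. We take
\[
z_a=\omega_a/\overline\omega_a,\qquad t=\omega/\overline\omega,\qquad\omega_1,\ldots,\omega_5,\omega\in\Q(i),
\]
and give the plane the $\Q$-structure in which $Z=\overline X$ and $Y\in\Q$. All seven points are then rational. We can clear denominators so that $\omega_a\in\Z[i]$.

Fix $\omega_1,\ldots,\omega_5$ and let $\omega$ vary. Let $\LL$ be the set of the 16 subsets of $\{1,\ldots,5\}$ of even size. For $I\in\LL$ put $\omega_I=\prod_{a\in I}\omega_a$ and $z_I=\prod_{a\in I}z_a$.

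\begin{prop}
\label{first}
If the $z_I$ are distinct, then this pencil satisfies Assumption I. The vanishing cycles are
\[
v_\emptyset=\{67\},\qquad v_{ab}=\{ab7\},\qquad v_{abcd}=\{abcd67\},\qquad v_\infty=\{123457\}=\{6\}.
\]
\end{prop}

\begin{proof}
The line $P_aP_b$ meets the secant at $t=z_az_b$. A conic through $P_a,P_b,P_c,P_d$ meets it at two values of $t$ whose product is $z_az_bz_cz_d$. The hypothesis gives $z_a\neq z_b$ and $z_az_b\neq1$, so $P_1,\ldots,P_6$ are in general position.

On their cubic surface, the secant has class $h-e_6$. It meets $e_6$ at $t=1$, the ten lines $P_aP_b$ at $t=z_{ab}$, and the five conics through $P_6$ at $t=z_{abcd}$. It meets the conic $XZ=Y^2$ at $t=0$ and $t=\infty$, and it meets none of the other 27 lines. These intersections are distinct and transversal. Lemma~\ref{node} gives (b) and the vanishing cycles.

The $v_I$ for $I=\emptyset,12,13,14,15,23$ are a basis of $M$, which gives (c). For (d), take a general rational point $P$ on the conic through $P_2,\ldots,P_6$. Let $P_7$ be the point where the line $P_1P$ meets the secant. Then $P$ gives a rational point of contact of a bitangent.
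\end{proof}

\subsection{Checking Assumption II}

Let us first treat the $\omega_a$ and $\overline\omega_a$ as ten independent variables. Let $k$ be the field they generate over $\Q(i)$. We form $\varphi$ and the $\tau_m$ over $k$. Say that $\gamma\in M_{k(x,y)}$ is balanced if
\[
\gamma=c+\sum_{I\in\LL}\epsilon_Iv_I\otimes\Lambda_I+v_\infty\otimes\omega^e\,\overline\omega^{\,e'},\qquad c\in M_k,
\]
and, for each $I\in\LL$, the function $\la\gamma+\epsilon_I\tau_I,v_I\ra$ is a square on the line $\Lambda_I=0$.

\begin{lemma}
\label{linear}
If $\gamma$ is balanced, then there is an $m\in M$ with $\epsilon_I=\la m,v_I\ra$ for all $I\in\LL$.
\end{lemma}

\begin{proof}
We use the valuations of $k$ along the divisors $z_a=z_b$ and $z_az_b=1$. Attach to them the elements $\alpha=\{ab\}$ and $\alpha=\{ab6\}$ of $M$ respectively.

Apply Lemma~\ref{node} with $P_a$ moving on the conic $XZ=Y^2$. For general values of the other parameters, it meets lines of the cubic surface at 18 distinct values of $z_a$. These are $0$, $\infty$, the $z_b^{\pm1}$, and the eight solutions of $z_I=t$ with $a\in I$. So $\alpha$ is the vanishing cycle along our divisor. As in (\ref{tau}), we get $\ord c_m=\la m,\alpha\ra\alpha$.

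From the list in Proposition~\ref{first}, we have $\la\alpha,v_I\ra=1$ exactly when $z_I$ coincides with another $z_{I'}$ along the divisor. In that case $I'$ is the symmetric difference of $I$ and $\{ab\}$, we have $v_{I'}=v_I+\alpha$, and $\Lambda_{I'}(\omega_I)$ has valuation 1. All other non-zero $\Lambda_{I''}(\omega_I)$ are units, as are $\omega_I$ and $\overline\omega_I$.

Evaluate $\la\gamma+\epsilon_I\tau_I,v_I\ra$ at $\omega=\omega_I$ and take the valuation. When $\la\alpha,v_I\ra=0$, we get $\la\ord c,v_I\ra=0$. These $v_I$ span $\alpha^\perp$. Indeed, for $\alpha=\{12\}$ we can use $I=\emptyset,12,34,35,45$, and for $\alpha=\{126\}$ we can use $I=13,14,15,23,1345$. Thus $\ord c=\sigma\alpha$ with $\sigma\in\F_2$. When $\la\alpha,v_I\ra=1$, we get
\[
0=\sigma+\epsilon_I\la m_I,\alpha\ra+\epsilon_{I'}+\epsilon_I\la m_I,v_I+\alpha\ra=\sigma+\epsilon_I+\epsilon_{I'}.
\]
So $\epsilon_I+\epsilon_{I'}$ is the same for all pairs that come together along a given divisor.

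The functions $I\mapsto\la m,v_I\ra$ also have this property. After subtracting one of them, we may suppose that $\epsilon$ vanishes at $\emptyset,12,13,14,15,23$. For $a\geq2$, the divisor $z_1=z_a$ shows that $\epsilon_{ab}$ does not depend on $b\notin\{1,a\}$. Hence $\epsilon$ vanishes on all sets of size 2. The divisor $z_az_b=1$ then gives $\epsilon_{abcd}=\epsilon_{cd}+\epsilon_{ab}+\epsilon_\emptyset=0$.
\end{proof}

\begin{lemma}
\label{section}
For some $c_R$ and $c_{R'}$ in $M_k$ we have
\[
F(R)=c_R+v_\infty\otimes\overline\omega,\qquad F(R')=c_{R'}+v_\infty\otimes\omega.
\]
In particular $d_0=v_\infty$. On each line $\Lambda_I=0$ we have $\la F(R),v_I\ra=\la\varphi,v_I\ra$.
\end{lemma}

\begin{proof}
A section passes through a node exactly when it meets the $(-2)$-curve. At $t=z_I$, the relevant line of the cubic surface meets the secant only at $P_7$, so it misses $R$ and $R'$. Thus $F(R)$ and $F(R')$ are unramified there, and the last statement follows from (\ref{const}).

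At $t=0$ we have $P_7=R$, and the $(-2)$-curve comes from the conic $XZ=Y^2$. The section $R'$ meets it. The section $R$ meets $e_7$ in the direction of the secant, which is transversal to the conic, so it does not. Thus $F(R)$ is unramified at $t=0$, and $R-R'$ generates the component group $\Z/2\Z$. So does $m_\infty$, since $\tau_\infty$ is ramified. Hence $\ord F(R')=\ord\tau_\infty=v_\infty$. At $t=\infty$ the roles are reversed. Finally, $F(R)$ is homogeneous of degree $d_0$.
\end{proof}

\begin{prop}
\label{second}
For $(\omega_1,\ldots,\omega_5)$ outside a thin subset of $\Q(i)^5=\Q^{10}$, the pencil satisfies Assumptions I and II.
\end{prop}

\begin{proof}
Consider first an element $\xi=(n,c,\epsilon)$ of $G$ for the generic pencil. By Lemma~\ref{section}, the class $\gamma_\xi+nF(R)$ is balanced. By Lemma~\ref{linear}, we have $\epsilon_I=\la m,v_I\ra$ for some $m$. Equation (\ref{sum}) then gives $0=d(\xi)=nv_\infty$, so $n=0$. Allowing for $\epsilon_\infty$, there are at most $2^7$ possibilities for $\epsilon$.

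A pair $(n,\epsilon)$ with $d=0$ comes from $G$ exactly when the equations $\la c,v_I\ra=r_I(n,0,\epsilon)$ have a solution $c$, and the solution is then unique. They have a solution exactly when $\prod_{I\in E}r_I(n,0,\epsilon)$ is a square for every $E\subset\LL$ with $\sum_{I\in E}v_I=0$. These products are finitely many rational functions of the ten parameters. Their formation commutes with specialization on a dense open set. Outside a thin set, those that are not squares specialize to non-squares. No new pair $(n,\epsilon)$ then occurs, and Assumption II follows. Assumption I is Proposition~\ref{first}.
\end{proof}

\subsection{Mordell-Weil ranks 0 and 1}

\begin{thm}
\label{main}
The smooth plane quartics $C$ over $\Q$ that have all of the following properties are Zariski dense in ${\cal M}_3$.
\begin{enumerate}
\item[(i)] The Jacobian $J$ has Mordell-Weil rank 0 over $\Q$, and ${\rm End}(J_{\overline\Q})=\Z$.
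\item[(ii)] The group $\Sh(\Q,J)[2^\infty]$ is isomorphic to $(\Z/2\Z)^2$.
\item[(iii)] The curve $C$ has 28 rational bitangents and has points over every completion of $\Q$.
\item[(iv)] The curve $C$ has no point of odd degree over $\Q$, and only finitely many points of degree 2.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Z$ be the set of parameters in $\Q^{10}\times\PP^1(\Q)$ whose curve has the properties in Theorem~\ref{pencil}. By Proposition~\ref{second}, the fibers of $Z$ over the complement of a thin subset of $\Q^{10}$ are not thin. By Hilbert's irreducibility theorem, $Z$ itself is not thin (see \cite{BFP}).

The family dominates ${\cal M}_3$, so its generic Jacobian has geometric endomorphism ring $\Z$. The rational specializations with a larger ring lie in a thin set (see \cite{No}). What remains of $Z$ is Zariski dense, and so is its image in ${\cal M}_3$.

Only the statement on points of degree 2 is left. Since $C$ is not hyperelliptic, distinct effective divisors of degree 2 are inequivalent. As $J(\Q)$ is finite, only finitely many of them are rational.
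\end{proof}

If $R$ and $R'$ are rational instead of conjugate, the first three steps give the other rank that one expects to be common.

\begin{thm}
\label{one}
The smooth plane quartics over $\Q$ whose Jacobian $J$ has Mordell-Weil rank exactly 1 and $\Sh(\Q,J)[2]=0$ are Zariski dense in ${\cal M}_3$.
\end{thm}

\begin{proof}
Let $\omega_a$ and $\overline\omega_a$ now be independent rational numbers, and let $\omega$ and $\overline\omega$ be rational coordinates on $\PP^1$. All 18 singular fibers are rational, and we put all of them in $\LL$. Lemma~\ref{primes} then follows, without the prime $\ell$, from the theorem of Green, Tao and Ziegler \cite{GT,GTZ}. It says that linear polynomials with pairwise independent homogeneous parts, and with no prime dividing all values of their product, are simultaneously prime (up to sign) at points of any open sector.

Outside a thin set of parameters, the even part of $G$ has dimension at most 7. This follows from Lemma~\ref{linear} as in Proposition~\ref{second}, since $d=0$ forces $e=e'$. Steps 1 to 3 do not use Assumption II. They give a non-thin set of fibers with $\dim S^2(\Q,J)\leq7$.

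On these fibers, (\ref{tau}) shows that $F$ is injective on $J[2]$. So the image of the torsion of $J(\Q)$ is $F(J[2])$. By Lemma~\ref{section}, the class $F(R-R')$ is ramified at the primes belonging to $t=0$ and $t=\infty$, but at none of the 16 primes $p_I$. It is therefore not in $F(J[2])$. Hence the rank is 1 and $\Sh(\Q,J)[2]=0$. Density follows as in Theorem~\ref{main}.
\end{proof}

\section{Related results in the literature}
\label{lit}

Descent by bitangents was used for one quartic in \cite[\S4]{Sc}, and extended to arbitrary quartics by Bruin, Poonen and Stoll \cite{BPS}. Bruin and Lewis \cite{BL} ran it on a large sample of quartics with rational bitangents. They observed that an everywhere locally trivial torsor often inflates the Selmer group. In our curves $\Pic^1(C)$ is such a torsor, and Step 4 proves that it is non-trivial. Improving a rank bound by a descent on $\Pic^1$, as in Lemma~\ref{ct}, is an idea of Creutz \cite{Cr}. Thorne has studied 2-descent for quartics with a marked point through invariant theory \cite{Th1,Th2}. The coordinates $z_a,t$ are a form of Looijenga's description of quartics with a marked bitangent by a torus of type $E_6$ \cite{Lo}.

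Controlling a Selmer group in a pencil by means of prime values and auxiliary primes is Swinnerton-Dyer's method \cite{SD}. Assumption II is an analog of Condition (D) of Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS}. Those papers treat genus 1 and assume Schinzel's hypothesis. Koymans and Pagano \cite{KP} and Zywina \cite{Zy} obtained exact ranks of elliptic curves by combining descent with theorems on patterns of primes. Koymans and Morgan \cite{KM} constructed Jacobians of rank 1 from hyperelliptic curves. Our use of the quadratic forms of \cite{PR} to follow the effect of one prime is modeled on Klagsbrun, Mazur and Rubin \cite{KMR}.

Theorem~\ref{aw} builds on work of Green and Sawhney \cite{GS}. Achenjang and Woo apply it to conic bundles and to twists of elliptic curves. For the latter they use linear changes of variables suggested by Pagano, which may be compared with the rotations in Lemma~\ref{primes}.

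The finiteness of Tate-Shafarevich groups has recently been announced; see its use in \cite{Ge}. Finiteness makes the rank of a given Jacobian computable, but does not say which ranks occur. We have not used it.

\end{document}
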